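# Sorting under partial information with (1+o(1))·OPT comparisons in optimal time

Claude

*Autonomous unpublished manuscript*

## Abstract

We are given $n$ items and the outcomes of $m$ earlier comparisons, and must finish sorting the items. Let $T$ be the number of consistent total orders, and let OPT be the exact minimum worst-case number of further comparisons. Haeupler, Hladík, Iacono, Rozhoň, Tarjan and Tětek gave an algorithm that makes $O(\mathrm{OPT})$ comparisons in optimal time $O(n+m+\log T)$. We give a deterministic algorithm with the same running time that makes only $(1+o(1))\,\mathrm{OPT}$ comparisons. This holds even where OPT exceeds $\log T$ by a constant factor. We also attain Fredman's bound of $\log T+O(n)$ comparisons in deterministic almost-linear time.

## 1. Introduction

The input is a DAG $G$ with $n$ vertices and $m$ arcs. It defines a partial order $P=(V,\prec)$. We must determine a hidden linear extension $<$ of $P$ by comparing vertices.

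Let $T=T(P)$ be the number of linear extensions. Let $\mathrm{OPT}(P)$ be the minimum height of a comparison tree that identifies the hidden one. This is the worst-case cost of the best deterministic algorithm tailored to $P$, with unlimited computation. Logarithms are binary. Running times are for a word RAM with $\Theta(\log n)$-bit words.

### Previous results

| Source | Comparisons | Total time |
|---|---|---|
| Fredman [8] | $\log T+2n$ | superpolynomial |
| Kahn and Saks [14] | $O(\log T)$ | superpolynomial |
| Kahn and Kim [13], as analysed in [6] | $9.82\log T$ | polynomial |
| Cardinal et al. [6] | $15.09\log T$ | $O(n^{2.5})$ |
| Cardinal et al. [6] | $(1+\varepsilon)\log T+O_\varepsilon(n)$ | $O(n^{2.5})$ |
| Haeupler et al. [9], then [10, 16] | $O(\log T)$ | $O(n+m+\log T)$ |

The last running time is optimal. Rutschmann [16] refined it in 2026 to $O(m)$ preprocessing followed by $O(\log T)$ sorting time. The balanced-pair constant behind [14] has also been improved; see [1].

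These results all measure comparisons against $\log T$. No bound in terms of $\log T$ and $n$ of the forms above gives an approximation ratio tending to one, because $\mathrm{OPT}-\log T$ can be of the same order as both. For example, stack $k$ copies of the three-element poset with one relation, each copy above the previous one. Then $n=3k$ and $T=3^k$, while $\mathrm{OPT}=2k>1.26\log T$.

### New results

**Theorem 1.** There is a deterministic algorithm that sorts every DAG in $O(n+m+\log T)$ time with at most
$$\mathrm{OPT}(P)+O\!\left(\frac{\log T}{\log\log\log n}\right)=(1+o(1))\,\mathrm{OPT}(P)$$
comparisons. Also, for every $\varepsilon>0$, there is a deterministic algorithm that makes at most $(1+\varepsilon)\mathrm{OPT}(P)$ comparisons on every input, in time $O(n+m+\log T)+O_\varepsilon(1)$.

This replaces the constant factor in the main theorem of [9] by $1+o(1)$. There is no additive $O(n)$ term, so the guarantee also applies when OPT is far smaller than $n$. To my knowledge, no such ratio was known even in polynomial time.

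We also improve the known algorithms with leading term $\log T$.

**Theorem 2.** Suppose a longest path of $G$ has $n-r$ vertices, where $r\ge1$. There are deterministic algorithms that use

- **(a)** $\log T+O\big(r\log(2+\frac{\log T}{r})\big)$ comparisons and $O(n+m+\log T)$ time;
- **(b)** at most $\log T+4.5n$ comparisons and $(n+m)^{1+o(1)}$ time.

Part (a) implies the $(1+\varepsilon)\log T+O_\varepsilon(n)$ bound of [6], now in optimal time. The example above shows that the linear term in (b) is necessary.

Theorem 1 is an asymptotic result, and its lookup tables are impractically large. It concerns total time. We do not obtain the preprocessing/sorting split of [16], and we do not treat top-$k$ sorting.

### Approach and credits

The algorithm cuts the hidden order into small consecutive buckets. It then sorts each bucket with a precomputed optimal decision tree, an idea used by Pettie and Ramachandran [15] for minimum spanning trees. The main work is to show that the costs of the two stages add up to little more than OPT.

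Treating a longest chain separately and using greedy chain partitions both come from [6]. Inserting a vertex by finger search from its last predecessor comes from [10].

## 2. Preliminaries

Write $\Lambda=\log T$ and $\log^+a=\log\max(a,1)$. Fix a topological order $\sigma$ of $G$. Fix a longest path $c_1\prec\dots\prec c_h$, called the *spine*. Let $Y$ be the set of the other $r=n-h$ vertices.

For $v\in Y$, let $I_v$ be the set of indices $i$ such that $c_i$ is incomparable with $v$. Then
$$I_v=\{i:\mathrm{lo}(v)<i<\mathrm{hi}(v)\}.$$
Here $\mathrm{lo}(v)$ is the last index with $c_i\prec v$ (or $0$), and $\mathrm{hi}(v)$ is the first index with $v\prec c_i$ (or $h+1$). Both functions are monotone along $\prec$. All these objects can be computed in $O(n+m)$ time without comparisons.

We use five standard facts.

**(F1)** $\Lambda\le\mathrm{OPT}(P)$.

**(F2)** Neither adding relations nor passing to an induced subposet increases $T$.

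**(F3)** For a poset $Q$ and $F\subseteq Q$, binary insertion gives $\mathrm{OPT}(Q)\le\mathrm{OPT}(Q-F)+|F|\lceil\log|Q|\rceil$.

**(F4)** $r\le\Lambda$. Indeed, the $h$ levels $V_i$ of $P$ can be permuted independently, so $T\ge\prod_i|V_i|!\ge2^{n-h}$.

**(F5)** Let $Q$ have $q$ elements. If positive weights $a_v$ sum to at most $q$ on every chain of $Q$, then
$$\sum_v\log a_v\le\log T(Q)+q\log e.$$

Fact (F5) is the volume argument of [6, 9, 13]. Let $t_v$ be the largest weight of a chain with top element $v$. The intervals $(t_v-a_v,t_v)\subseteq(0,q)$ are ordered consistently with $Q$. If independent uniform points of $(0,q)$ all land in their respective intervals, their order is a linear extension. Hence $T(Q)/q!\ge\prod_v(a_v/q)$. Now use $q!\ge(q/e)^q$.

## 3. A lower bound that adds local and global costs

Let $\gamma=(\gamma_1,\dots,\gamma_k)$ be an ordered partition of $V$ into nonempty parts. Write $\gamma(v)$ for the index of the part containing $v$. Call $\gamma$ *compatible* with $P$ if $u\prec v$ implies $\gamma(u)\le\gamma(v)$. In that case the *lag* of $v$ is
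$$d_{P,\gamma}(v)=\gamma(v)-\max\big(\{0\}\cup\{\gamma(u):u\prec v\}\big).$$

**Lemma 3.** Let $\gamma$ be compatible with $P$, with parts of size at most $2^\ell$ for an integer $\ell\ge0$. Write $d=d_{P,\gamma}$. For every $H\subseteq V$,
$$\sum_{v\in H}\log^+d(v)\le\Lambda+2|H|,\tag{1}$$
$$\sum_t\mathrm{OPT}(P[\gamma_t])+\sum_{v\in H}\log^+d(v)\le\mathrm{OPT}(P)+(\ell+2)|H|.\tag{2}$$

*Proof.* Let $F=\{v\in H:d(v)\ge1\}$ and $A_t=\gamma_t\setminus F$. A *placement* assigns to each $v\in F$ an integer $\phi(v)$ with $\gamma(v)-d(v)<\phi(v)\le\gamma(v)$. It defines a word
$$F_1A_1F_2A_2\cdots F_kA_k,$$
where $F_t$ lists $\phi^{-1}(t)$ in $\sigma$-order and each $A_t$ is a single symbol. Erasing the symbols of the empty sets $A_t$ gives a *skeleton*.

At most $|F|$ of the sets $A_t$ are empty. A placement is determined by its skeleton and by the pattern in which the erased symbols interleave with elements of $F$. That pattern is a binary string of a fixed length at most $2|F|$. So the set $S$ of skeletons satisfies
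$$|S|\ge4^{-|F|}\prod_{v\in F}d(v).$$

Replace each symbol $A_t$ in a skeleton by any linear extension of $P[A_t]$. The result is a linear extension of $P$. To see this, let $u\prec v$, and note that $u$ appears in $F_t$ or $A_t$ for some $t\le\gamma(u)$.

- If $v\in F$, then $\gamma(u)<\phi(v)$, so $u$ comes first.
- Otherwise $v\in A_{\gamma(v)}$. Then $u$ appears before this set, or inside it and before $v$.

Different choices give different orders. Thus $|S|\le T$, which proves (1).

For (2), an adversary restricts the hidden order to this family. It maintains a nonempty product $S'\times\prod_t\mathcal L_t$ of choices consistent with its answers, where $\mathcal L_t$ is a set of orders of $A_t$. Let $D(\mathcal L_t)$ be the minimum height of a comparison tree that identifies a member of $\mathcal L_t$. Use the potential
$$\log|S'|+\sum_tD(\mathcal L_t).$$

A comparison inside one set $A_t$ depends only on the order of $A_t$. Every other comparison depends only on the skeleton. In both cases, some consistent answer preserves the product form and lowers the potential by at most one. The potential is zero once the order is determined. Hence
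$$\mathrm{OPT}(P)\ge\log|S|+\sum_t\mathrm{OPT}(P[A_t]).$$
Applying (F3) to each part gives (2). ∎

## 4. Few vertices are exceptional

The next lemma says that, after removing a few vertices, the poset has small width and only a small part of the spine matters. The sets in the lemma are used only in the analysis.

**Lemma 4.** There are sets $X_x\subseteq Y$, for integers $x\ge1$, such that:

1. $Y\setminus X_x$ is a union of at most $2^x$ chains;
2. $\big|\bigcup_{v\in Y\setminus X_x}I_v\big|\le2^xr$;
3. $\sum_{x\in\{1,2,4,8,\dots\}}x|X_x|\le20\Lambda$.

*Proof.* We define two numbers $\kappa_v$ and $p_v$ for each $v\in Y$.

*Chain indices.* Repeatedly remove a longest chain from $P[Y]$. Let $\kappa_v$ be the round in which $v$ is removed. The chain removed in round $k$ has at most $r/k$ elements. So any chain $K$ of $P[Y]$ has at most $r/k$ elements with $\kappa_v\ge k$, and
$$\sum_{v\in K}\sqrt{\kappa_v}\le\sum_{k\ge1}\big(\sqrt k-\sqrt{k-1}\big)\frac rk\le r\sum_{k\ge1}k^{-3/2}\le3r.$$
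Apply (F5) with $a_v=\sqrt{\kappa_v}/3$, and then (F2) and (F4):
$$\sum_{v\in Y}\log\kappa_v\le2\Lambda+2r\log(3e)\le9\Lambda.\tag{3}$$

*Private spine indices.* Proceed in rounds until nothing changes. In each round, every $v\in Y$ in turn claims one unclaimed index of $I_v$, if there is one. Let $p_v$ be the number of indices that $v$ claims. We show that
$$\sum_{v\in Y}\log^+p_v\le\Lambda.\tag{4}$$

Let $Y'=\{v:p_v\ge1\}$, and select one claimed index for each $v\in Y'$. The $\prod_{v\in Y'}p_v$ possible selections give distinct index sets $Z$. For each $Z$, consider the bijections $g:Y'\to Z$ with $g(v)\in I_v$ for all $v$. Choose one that maximizes $\sum_v\sigma(v)g(v)$, where $\sigma(v)$ is the position of $v$ in $\sigma$.

Suppose $u\prec v$ and $g(u)>g(v)$. Then
$$\mathrm{lo}(u)\le\mathrm{lo}(v)<g(v)<g(u)<\mathrm{hi}(u)\le\mathrm{hi}(v).$$
Swapping the two values is therefore allowed, and it increases the sum. This is a contradiction, so $g$ preserves order.

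Placing each $v$ just after $c_{g(v)}$ now gives a linear extension of the subposet formed by the spine and $Y'$. This extension determines $Z$. By (F2), inequality (4) follows.

*The sets.* Put $\omega_v=\max(\kappa_v,p_v)$ and $X_x=\{v:\omega_v\ge2^x\}$. Property 1 is immediate.

If $p_v<2^x$, then all of $I_v$ is claimed within the first $2^x$ rounds. At most $2^xr$ indices are claimed in those rounds, which gives property 2.

Finally, $v$ contributes at most $2\log\omega_v$ to the sum in property 3. That property therefore follows from (3) and (4). ∎

## 5. Finger search with leading constant one

We combine level links [11], growing degrees as in exponential search trees [2], and unbounded search [3].

**Lemma 5.** A sorted list $z_1<\dots<z_k=+\infty$ can be maintained under the following operations. Entries are specified by pointers, and $z_0=-\infty$.

- Insert a key immediately before a given entry, in $O(1)$ amortized time and with no comparisons.
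- Decide which of two entries comes first, in $O(1)$ time and with no comparisons.
- Given $z_i$ and a key $v>z_{i-1}$, find the least $j\ge i$ with $v\le z_j$. Put $\delta=\log^+(j-i)$. This takes $O(1+\delta)$ time and $\delta+O(\log(2+\delta))$ comparisons.

*Proof.* The second operation is order maintenance, for which Dietz and Sleator [7] give constant-time insertions and queries.

*The tree.* Store the keys in the leaves of a tree, all at level $0$. Let $k_\ell=2^{\lceil(3/2)^\ell\rceil}$. A node at level $\ell\ge1$ keeps its children in an array. It has at most $2k_\ell$ children, and at least $k_\ell$ unless it is the root. Each node stores its parent, its position in the parent's array, its right neighbour on its level, and its last key.

A nonroot node at level $\ell$ has at least $\lambda_\ell=k_1\cdots k_\ell$ leaves. Note that $\log\lambda_{\ell-1}\ge2(3/2)^\ell-3$.

*Insertion.* Insert the new leaf as a sibling of the given entry, and split overfull nodes in half. Adding a child to a level-$\ell$ node takes $O(k_\ell)$ time. If the list reaches size $k$, the total time is
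$$O\Big(k\sum_{\ell\ge1}k_\ell/\lambda_{\ell-1}\Big)=O(k).$$

*Search.* Let $a_\ell$ be the level-$\ell$ ancestor of $z_i$. Let $a_\ell^+$ be its right neighbour, or $a_\ell$ itself if there is none. Climb to the least $\ell$ such that $v$ is at most the last key of $a_\ell^+$. If $\ell=0$, one more comparison finishes the search.

Otherwise $z_j$ lies below the $t$-th node to the right of $a_{\ell-1}$, for some $t\ge2$. Counting the leaves in between gives
$$t\lambda_{\ell-1}\le2(j-i),$$
and hence $\ell=O(\log(2+\delta))$.

The candidates for this node are children of $a_\ell$ or $a_\ell^+$, so each is accessible in constant time. Find $\lceil\log t\rceil$ by exponential search over the exponents, and then find $t$ by binary search. This takes $\log t+O(\log(2+\log t))$ comparisons. Descending by binary searches takes at most $\log\lambda_{\ell-1}+\ell-1$ more.

The total is $\delta+O(\log(2+\delta))$ comparisons, and the time is $O(1+\delta)$. ∎

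**Proof of Theorem 2(a).** Start with the spine as a sorted list. Insert the vertices of $Y$ in $\sigma$-order. Search for each vertex from its last in-neighbour in the list, or from the start if it has none.

Let $d$ be the lag for the partition of the hidden order into singletons. The search for $v$ has $j-i\le d(v)$. By (1), $\sum_{v\in Y}\log d(v)\le\Lambda+2r$. Lemma 5 and concavity of the logarithm give both bounds. ∎

Together with (F4), this also recovers $\mathrm{OPT}(P)=O(\Lambda)$.

## 6. Coarse sorting

Fix integers $x\ge16$ and $s$ with $x\le s\le x^2$. Put
$$w=2^x,\qquad M=w^{10},\qquad b=w^{11}.$$

**The table.** For each DAG on at most $b$ labelled vertices, we precompute a greedy chain partition of its poset, obtained by repeatedly removing a longest chain. We also store its topological order if that is unique, and an optimal first comparison otherwise. Optimal comparisons come from the recurrence
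$$\mathrm{OPT}(Q)=1+\min_{u,v\text{ incomparable}}\max\{\mathrm{OPT}(Q+uv),\mathrm{OPT}(Q+vu)\}.$$
Building the table takes $2^{O(b^2)}$ time and no comparisons of input items. It is indexed by adjacency matrices. The time bound below assumes that $b^2$ bits fit in a word.

**Proposition 6.** Let $N=|X_x|+\Lambda/s$. A deterministic procedure $\mathrm{Coarse}(P,x,s)$ finds a partition $\beta$ of the hidden order into consecutive intervals, and a set $H\subseteq Y$, with the following properties.

1. Every part has at most $(s+1)M\le b$ elements. Every part except possibly the first and last has at least $M/2$ elements.
2. $|H|=O(N)$.
3. The number of comparisons is at most $\sum_{v\in H}\log^+d_{P,\beta}(v)+O(N\log s)$.
4. The time is $O(n+m+\Lambda+sN)+2^{O(b^2)}$.

All implied constants are absolute.

### 6.1 The procedure

**Strands.** Cut $Y$, in $\sigma$-order, into *groups* of $w^3$ vertices. The last group may be smaller. Take a greedy chain partition of the poset induced on each group. Cut each of these chains after every $s$ elements, and call the pieces *strands*. There are at most $r/s$ such cuts.

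**Zones.** Call $v\in Y$ *narrow* if $|I_v|\le w^5$. Choose a residue $\theta$ modulo $M$ that minimizes the number of pairs $(v,i)$ with $v$ narrow, $i\in I_v$ and $i\equiv\theta$. By averaging, there are at most $r/w^5$ such pairs.

The *initial pivots* are the vertices $c_i$ with $i\equiv\theta\pmod M$ and $i<h$. Cutting the hidden order just after each of them divides it into *zones*.

**Buckets.** We maintain a growing sorted list of pivots, ending in $+\infty$, using Lemma 5. Each pivot has a *bucket*. It contains the vertices placed so far that are at most this pivot and greater than the previous pivot. Initially the pivots are the initial pivots, and only the spine is placed.

A *fragment* is a nonempty intersection of a strand with a bucket. The placed vertices of a strand always form a prefix, so each fragment is an interval of its strand. A bucket is stored as an interval of the spine and a list of fragments. Every placed vertex points to its bucket.

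**Placing vertices.** While some vertex is unplaced, let $v$ be the first one in $\sigma$. All its predecessors are placed. Do one of the following.

- *Free placement.* If $I_v$ contains no index of an initial pivot, the zone of $v$ is known. If that zone also still consists of a single bucket, place $v$ there.
- *Search.* In all other cases, add $v$ to $H$. Find its bucket by finger search, starting from the last bucket that contains an in-neighbour of $v$, or from the first bucket if there is none. Then binary search the rest of $v$'s strand against the pivot of the bucket found. Place $v$ there, together with all later vertices of the strand that are below this pivot.

**Splitting.** Each step adds at most one fragment to one bucket. Suppose a bucket reaches $M$ fragments. Use linear-time selection [4] to find the $(M/2)$-th smallest of their first elements, and make it a new pivot. Divide each fragment, and the spine interval, at this pivot by binary search.

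The left bucket has exactly $M/2$ fragments. The right bucket has between $M/2$ and $M$. If it has $M$, split it again. Each split uses $O(M\log s)$ comparisons and $O(sM)$ time.

The final buckets form $\beta$.

### 6.2 Analysis

Every vertex is placed correctly, so the parts of $\beta$ are consecutive intervals of the hidden order.

A final bucket contains at most $M$ spine vertices and fewer than $M$ fragments. Every bucket in a zone that has been split has at least $M/2$ fragments. Every zone except possibly the first and last has $M$ spine vertices. This proves property 1.

Write $X=X_x$. Call an initial pivot $c_i$ *live* if $i\in I_v$ for some $v\in Y\setminus X$. Call a zone *busy* if it is ever split, or if one of its two bounding pivots is live. Call a final bucket busy if its zone is busy.

**Claim A.** The number $q$ of busy final buckets is at most $r/w^3$.

*Proof.* Narrow vertices make at most $r/w^5$ pivots live.

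Suppose a non-narrow vertex makes $c_i$ live. Then $\bigcup_{v\in Y\setminus X}I_v$ contains at least $w^5$ indices at distance less than $w^5$ from $i$. These neighbourhoods are disjoint for different pivots. By Lemma 4, there are at most $wr/w^5$ such pivots.

So at most $2r/w^4$ pivots are live, and at most $4r/w^4$ unsplit zones are busy. Split zones contain at most $2r/M$ final buckets, since each of these has at least $M/2$ vertices of $Y$. Finally, $4r/w^4+2r/M\le r/w^3$. ∎

**Claim B.** The busy final buckets contain $O(N)$ fragments in total.

*Proof.* Assume $q\ge1$. Then $r\ge w^3$ by Claim A, so the number $g$ of groups is at most $2r/w^3$.

A *cell* is the intersection of a group with a busy final bucket. Along any chain of $P[Y]$, both the group index and the bucket index are nondecreasing. So a chain meets at most $g+q$ cells. Since $Y\setminus X$ is covered by $w$ chains, it meets at most
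$$w(g+q)\le3r/w^2$$
cells.

Now consider a group with $\xi$ vertices of $X$. When $a>\xi$ of its vertices remain, the next greedy chain has at least $(a-\xi)/w$ vertices. After $3xw$ rounds, the excess $a-\xi$ is therefore at most $w^3e^{-3x}<1$. So at most $\xi$ vertices of the group lie outside its first $3xw$ greedy chains.

Call a vertex *bad* if it is in $X$ or lies outside the first $3xw$ greedy chains of its group. There are at most $2|X|$ bad vertices.

Consider the nonempty intersections of greedy chains with busy final buckets. At most $2|X|$ of them contain a bad vertex. Each of the others is determined by a cell that meets $Y\setminus X$ and by one of $3xw$ chains. Each cut into strands adds at most one piece. The number of fragments is thus at most
$$2|X|+\frac{9xr}{w}+\frac rs=O(N),$$
where we used $xs\le x^3\le w$ and $r\le\Lambda$. ∎

**Property 2.** Distinct vertices of $H$ lie in distinct final fragments. Indeed, after the search for $v$, all unplaced vertices of its strand are separated from $v$ by a pivot, and pivots are never removed.

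Next, every $v\in H\setminus X$ lies in a busy zone. Since $v$ was not placed for free, either its zone had been split, or $I_v$ contains the index of an initial pivot $c_i$.

In the second case, take the bounding pivot of $v$'s zone that is on the same side of $v$ as $c_i$. It equals $c_i$ or lies between $v$ and $c_i$ in the hidden order. Its index therefore also lies in $I_v$, so it is live.

Claim B now gives $|H|\le|X|+O(N)=O(N)$.

**Property 3.** The number of splits is at most the number of final buckets in split zones. By Claim B this is $O(N/M)$. So splitting costs $O(N\log s)$ comparisons and $O(sN)$ time in total. The binary searches in strands cost $O(N\log s)$.

Put $\delta_v=\log^+d_{P,\beta}(v)$. Because pivots are never removed, the finger search for $v$ moves at most $d_{P,\beta}(v)$ buckets. It therefore uses at most $\delta_v+O(\log(2+\delta_v))$ comparisons.

By (1) and (F4), $\sum_{v\in H}\delta_v\le3\Lambda$. Since $\log(2+\delta)\le\log s+(2+\delta)/s$, the error terms sum to
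$$O(|H|\log s+\Lambda/s)=O(N\log s).$$

**Property 4.** A path between two vertices of a group stays within the interval of $\sigma$ spanned by that group. These intervals are disjoint. So we can compute all group posets in $O(n+m)$ time by propagating $w^3$-bit ancestor masks within each interval. The table then supplies their greedy chains.

The residue $\theta$ is found by prefix sums in $O(n+M)$ time. Finding the starting buckets takes $O(n+m)$ time using order queries. The finger searches take $O(\Lambda)$ time. Splits and strand searches take $O(sN)$ time, and the remaining work is $O(n)$.

This proves Proposition 6. ∎

## 7. Proof of Theorem 1

Let $J\ge4$ be an integer, and put $x=2^{4J}$. As before, $M=2^{10x}$ and $b=2^{11x}$.

> **Algorithm.** Run $\mathrm{Coarse}(P,x,x)$, obtaining $\beta$ and $H$. Sort each part $\beta_i$ optimally using the table. Concatenate the results.

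Each part is an interval of the hidden order, so every path between two of its vertices stays inside it. Thus $G[\beta_i]$ generates $P[\beta_i]$, and the table sorts this part with at most $\mathrm{OPT}(P[\beta_i])$ comparisons.

By Lemma 4, $N=O(\Lambda/x)$, and so $|H|=O(\Lambda/x)$. The total number $C$ of comparisons satisfies
$$C\le\sum_i\mathrm{OPT}(P[\beta_i])+\sum_{v\in H}\log^+d_{P,\beta}(v)+O\Big(\frac{\Lambda\log x}{x}\Big).\tag{5}$$

We will show that $C\le\mathrm{OPT}(P)+O(\Lambda/J)$. Applying Lemma 3 directly to $\beta$ would lose $\Theta(x|H|)$ comparisons, which may be $\Theta(\Lambda)$. We therefore pass to a smaller scale. This step occurs only in the analysis.

### 7.1 Choosing a smaller scale

Let $P'$ be obtained from $P$ by putting all of $\beta_i$ below all of $\beta_j$ whenever $i<j$. Then $\log T(P')\le\Lambda$. Inequality (2), applied to $P'$ and $\beta$ with the empty set, gives
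$$\sum_i\mathrm{OPT}(P[\beta_i])\le\mathrm{OPT}(P').\tag{6}$$

Let $X'_y$ denote the sets of Lemma 4 for $P'$. By property 3 of that lemma, there is a $y\in\{2^J,2^{J+1},\dots,2^{2J}\}$ with $y|X'_y|\le20\Lambda/J$. Put $N'=|X'_y|+\Lambda/y^2$. Since $2^J\le y\le x/2^{2J}$,
$$yN'=O(\Lambda/J)\qquad\text{and}\qquad y|H|=O(\Lambda/J).\tag{7}$$

Consider the following way to sort $P'$. Run $\mathrm{Coarse}(P',y,y^2)$, and then sort each resulting part $\gamma_t$ with an optimal tree for $P[\gamma_t]$.

On some linear extension $\pi$ of $P'$, this method makes at least $\mathrm{OPT}(P')$ comparisons. Let $\gamma$ and $H'$ be the outputs of Coarse on $\pi$. By Proposition 6, the parts of $\gamma$ have size at most $2^{11y}$, we have $|H'|=O(N')$, and
$$\mathrm{OPT}(P')\le\sum_t\mathrm{OPT}(P[\gamma_t])+\sum_{v\in H'}\log^+d_{P',\gamma}(v)+O(N'\log y).\tag{8}$$
Both $\beta$ and $\gamma$ partition $\pi$ into intervals. In particular, $\gamma$ is compatible with $P$.

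### 7.2 Combining the two lags

**Claim C.** For every vertex $v$,
$$\log^+d_{P,\beta}(v)+\log^+d_{P',\gamma}(v)\le\log^+d_{P,\gamma}(v)+O(y).$$

*Proof.* Write $a=d_{P,\beta}(v)$, $d'=d_{P',\gamma}(v)$ and $d=d_{P,\gamma}(v)$. Since $P'$ extends $P$, we have $d'\le d$. This settles the case $a\le2$.

Suppose $a\ge3$ and $v\in\beta_i$. None of the parts $\beta_{i-a+2},\dots,\beta_{i-1}$ is the first or last part. Together they therefore contain at least $(a-2)M/2\ge aM/6$ vertices.

In $\pi$, these vertices come after all $P$-predecessors of $v$ and before $v$. So they lie in at most $d+1$ parts of $\gamma$, which gives
$$aM/6\le(d+1)2^{11y}.$$

The vertex immediately before $\beta_i$ in $\pi$ is a $P'$-predecessor of $v$. Hence $\max(d',1)\le|\beta_i|\le(x+1)M$. Combining the two bounds,
$$a\cdot\max(d',1)\le6(x+1)\,2^{11y}(d+1).$$
Take logarithms, and use $\log(x+1)=O(y)$ and $\log(d+1)\le\log^+d+1$. ∎

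Substitute (6) and (8) into (5). Apply Claim C to every vertex of $H\cup H'$, and bound the errors using (7). This gives
$$C\le\sum_t\mathrm{OPT}(P[\gamma_t])+\sum_{v\in H\cup H'}\log^+d_{P,\gamma}(v)+O(\Lambda/J).$$
Now apply (2) to $P$, $\gamma$ and $H\cup H'$, with $\ell=11y$. By (7) again,
$$C\le\mathrm{OPT}(P)+(11y+2)|H\cup H'|+O(\Lambda/J)=\mathrm{OPT}(P)+O(\Lambda/J).$$

### 7.3 Running time and the choice of $J$

In the call that the algorithm actually makes, $sN=xN=O(\Lambda)$. Building the adjacency matrices of all parts takes $O(n+m)$ time. Each comparison in the final stage requires one table lookup and one bit update, and there are $O(\Lambda)$ such comparisons. The total time is
$$O(n+m+\Lambda)+2^{O(b^2)},\qquad b=2^{11\cdot16^J}.$$

For the first assertion of the theorem, take the largest $J$ with $b^2\le\sqrt{\log n}$. Then $J=\Theta(\log\log\log n)$, each matrix fits in a word, and the table takes $o(n)$ time. For the finitely many $n$ that admit no $J\ge4$, use the algorithm of Theorem 2(a).

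For the second assertion, take $J$ to be a sufficiently large multiple of $\lceil1/\varepsilon\rceil$. The table time then depends only on $\varepsilon$. If $b^2$ bits do not fit in a word, then $n$ is itself bounded in terms of $\varepsilon$.

In both cases, (F1) turns the additive error into the stated ratio. ∎

## 8. Proof of Theorem 2(b)

We compute approximate graph-entropy weights, in the sense of [13], by minimum-cost flow. We then use them to set the step sizes of a search in the style of Hwang and Lin [12].

**Good weights exist.** Let $\Pi\subseteq[0,1]^V$ be the convex hull of the indicator vectors of directed paths in $G$, including one-vertex paths. Let $\mu^*\in\Pi$ maximize $\sum_v\log\mu_v$. Its coordinates are positive.

The derivative at $\mu^*$ in the direction of any path $K$ is nonpositive. This says that
$$\sum_{v\in K}1/\mu_v^*\le n.$$
In particular, $\mu_v^*\ge1/n$. Every chain is contained in a path, so (F5) gives
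$$\sum_v\log(1/\mu_v^*)\le\Lambda+n\log e.$$

**Computing weights.** Let $U$ be the power of two in $[n,2n)$. Let $\varphi$ be the piecewise linear interpolation of $\log$ at $1,2,4,\dots,U$. Then $0\le\log t-\varphi(t)<0.1$ on $[1,U]$.

Build a flow network as follows.

- Split each vertex $v$ into $v^-$ and $v^+$.
- Add arcs of cost zero and capacity $U$ from a source to every $v^-$, from every $v^+$ to a sink, and from $u^+$ to $v^-$ for every arc $uv$ of $G$.
- Force one unit of flow from $v^-$ to $v^+$, using demands.
- For $0\le i<\log U$, add an arc from $v^-$ to $v^+$ with capacity $2^i$ and cost $-U/2^i$.

A minimum-cost flow of value $U$ maximizes $\sum_v\varphi(f_v)$, where $f_v\in[1,U]$ is the flow through $v$.

Van den Brand et al. [5] compute an exact minimum-cost flow deterministically in $E^{1+o(1)}$ time on a network with $E$ arcs and polynomially bounded integral demands, costs and capacities. Here $E=O(m+n\log n)$.

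The network is acyclic, so path decomposition shows that $\mu=f/U$ lies in $\Pi$. Also, $U\mu^*$ is the vector of vertex throughputs of a feasible fractional flow. Hence
$$\sum_v\log(1/\mu_v)\le\Lambda+(\log e+0.1)\,n.\tag{9}$$

**Sorting.** Let $k_v\ge1$ be the power of two with $1/\sqrt2\le k_v\mu_v<\sqrt2$. Insert all vertices, in $\sigma$-order, into an initially empty sorted list.

To insert $v$, start at its last in-neighbour in the list, or before the first entry if it has none. Compare $v$ with every $k_v$-th entry after that point, until reaching a larger entry or passing the end. Finish by binary search among the at most $k_v$ remaining positions. With a balanced tree that supports rank and selection, all insertions take $O(m\log n+n\log^2n)$ time.

Let $\rho(v)$ be the rank of $v$ in the hidden order. Let $d(v)$ be its lag for the partition of that order into singletons. Inserting $v$ takes at most
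$$\log k_v+\lceil d(v)/k_v\rceil\le\log(1/\mu_v)+\tfrac32+\sqrt2\,\mu_vd(v)\tag{10}$$
comparisons.

For each $i\in\{1,\dots,n\}$, the set $\{v:\rho(v)-d(v)<i\le\rho(v)\}$ is an antichain, because $u\prec v$ implies $\rho(u)\le\rho(v)-d(v)$. A path meets an antichain at most once, so this set has $\mu$-weight at most one. Summing over $i$ gives
$$\sum_v\mu_vd(v)\le n.$$

By (9) and (10), the total number of comparisons is at most
$$\Lambda+\big(\log e+0.1+1.5+\sqrt2\big)n\le\Lambda+4.5n.\qquad∎$$

## References

1. M. Aires, S. H. Chan, I. Pak, G. Panova. Breaking the infinite barrier in the 1/3–2/3 conjecture. arXiv:2609.30888, 2026.
2. A. Andersson, M. Thorup. Dynamic ordered sets with exponential search trees. *J. ACM*, 2007.
3. J. L. Bentley, A. C. Yao. An almost optimal algorithm for unbounded searching. *Inf. Process. Lett.*, 1976.
4. M. Blum, R. W. Floyd, V. Pratt, R. L. Rivest, R. E. Tarjan. Time bounds for selection. *J. Comput. Syst. Sci.*, 1973.
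5. J. van den Brand, L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. FOCS 2023; arXiv:2309.16629.
6. J. Cardinal, S. Fiorini, G. Joret, R. M. Jungers, J. I. Munro. Sorting under partial information (without the ellipsoid algorithm). *Combinatorica*, 2013; arXiv:0911.0086.
7. P. F. Dietz, D. D. Sleator. Two algorithms for maintaining order in a list. STOC 1987.
8. M. L. Fredman. How good is the information theory bound in sorting? *Theor. Comput. Sci.*, 1976.
9. B. Haeupler, R. Hladík, J. Iacono, V. Rozhoň, R. E. Tarjan, J. Tětek. Fast and simple sorting using partial information. SODA 2025; arXiv:2404.04552.
10. I. van der Hoog, E. Rotenberg, D. Rutschmann. Simpler optimal sorting from a directed acyclic graph. SOSA 2025; arXiv:2407.21591.
11. S. Huddleston, K. Mehlhorn. A new data structure for representing sorted lists. *Acta Informatica*, 1982.
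12. F. K. Hwang, S. Lin. A simple algorithm for merging two disjoint linearly ordered sets. *SIAM J. Comput.*, 1972.
13. J. Kahn, J. H. Kim. Entropy and sorting. *J. Comput. Syst. Sci.*, 1995.
14. J. Kahn, M. Saks. Balancing poset extensions. *Order*, 1984.
15. S. Pettie, V. Ramachandran. An optimal minimum spanning tree algorithm. *J. ACM*, 2002.
16. D. Rutschmann. Sorting under partial information with optimal preprocessing time via unified bound heaps. arXiv:2604.12653, 2026.
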